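\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZN}{\mathbb{Z}_N^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\title{Limit laws for the maximum, the minimum and the level sets of local times on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We run the simple random walk on the two-dimensional torus for a time at least of the order of the cover time. We prove that the centered maximum of the local times converges in law to a randomly shifted Gumbel variable. So does the minimum, if the time exceeds the cover time by a fixed factor. We also identify the full extremal processes, and the scaling limits of the thick and thin points at all intermediate levels. The limits are governed by the multiplicative chaos of the zero-average Gaussian free field. This sharpens the exponents found by Abe [Electron. Commun. Probab., {\bf 20} (2015)] to limit laws.
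\end{abstract}
\textit{MSC 2020}: 60J55; 60G70; 60G60\\
\textit{Keywords}: Local times; Extremal processes; Gaussian free fields; Multiplicative chaos.

\section{Introduction}
The local times of a planar random walk are tied to the Gaussian free field (GFF) by the second Ray-Knight theorem \cite{EKMRS}. The large values of the GFF are well understood. Biskup and Louidor found the limits of its extremal process \cite{BLconf, BLfull} and of its intermediate level sets \cite{BLint}.

For the walk on the torus at a multiple of the cover time, Abe \cite{A} found the leading orders of the maximum and the minimum of local times, and the growth exponents of the level sets. In planar domains with wired boundary, Abe and Biskup \cite{AB} and Abe, Biskup, and Lee \cite{ABL} obtained scaling limits of the level sets strictly between the extremes. Limit laws for the maximum are known on regular trees \cite{Atree, ABtree}. Recently, limit laws for the cover time were proved by Louidor and Saglietti \cite{LS} in wired domains, by Zhou \cite{Z} on the discrete torus, and by Dembo, Rosen, and Zeitouni \cite{DRZ} for Brownian motion on the torus.

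In this paper, we prove limit laws on the torus at every level treated in \cite{A}, including the two extreme ones. For the maximum and the minimum in this regime, we know of no earlier result beyond the leading order.

Let $X$ be the simple random walk on $\ZN=(\mathbb{Z}/N\mathbb{Z})^2$ with jump rate $1$, started at $0$. Put
$$L_T(x):=\int_0^T 1_{\{X_s=x\}}ds,\quad \tau_t:=\inf\{T: L_T(0)>t\},\quad t_\theta:=\tfrac4\pi\theta(\log N)^2,$$
$$g:=2/\pi,\quad \alpha:=2/\sqrt g,\quad m_N:=2\sqrt g\log N-\tfrac34\sqrt g\log\log N.$$
The thick and thin points of \cite{A} are the sets
$$\mathcal L_N^\pm(\eta,\theta):=\{x: \pm(L_{\tau_{t_\theta}}(x)-t_\theta)\ge \eta\sqrt{2t_\theta}\cdot2\sqrt g\log N\},$$
where $\theta>0$ for the sign $+$ and $\theta>1$ for the sign $-$. The main theorem of \cite{A} says that, with high probability,
\begin{equation}\label{abe}
|\mathcal L_N^\pm(\eta,\theta)|=N^{2-2\lambda^2+o(1)},\qquad \lambda=\sqrt{\theta\pm2\eta\sqrt\theta}-\sqrt\theta,
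\end{equation}
if $0<\eta<1\pm\frac1{2\sqrt\theta}$, and that the set is empty if $\eta>1\pm\frac1{2\sqrt\theta}$.

We next describe our limits. Let $\Phi$ be the zero-average GFF on $\T:=\R^2/\mathbb{Z}^2$, with covariance operator $4(-\Delta)^{-1}$. Let $\Phi_\delta$ be its convolution with a fixed smooth, radial, compactly supported mollifier at scale $\delta$. For $0<\gamma\le1$, the multiplicative chaos of $\Phi$ is the limit in probability
\begin{equation}\label{chaos}
Z_\gamma(\Phi)(du):=\lim_{\delta\downarrow0}\big(\log\tfrac1\delta\big)^{\frac12 1_{\{\gamma=1\}}}\,\delta^{2\gamma^2}e^{\alpha\gamma\Phi_\delta(u)}du.
\end{equation}
It is almost surely finite, nonzero and non-atomic; see \cite{B, P}. For a finite measure $Z$ on $\T$, set
$$\Pi_\gamma[Z]:=Z(du)\otimes e^{-\alpha\gamma y}dy\quad(\gamma<1),\qquad \Pi_1[Z]:=\sum_i\sum_{z\in\mathbb{Z}^2}\delta_{(u_i,\,y_i-\omega_i(z))}.$$
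Here $\{(u_i,y_i,\omega_i)\}$ is a Poisson process of intensity $Z(du)\otimes e^{-\alpha y}dy\otimes\nu(d\omega)$, and $\nu$ is the cluster law of the discrete GFF from \cite{BLfull}. Under $\nu$, $\omega\ge0$ and $\omega(0)=0$. If $Z$ is random, it is sampled first.

Take deterministic times $T_N$ with
$$\frac{T_N}{\frac4\pi N^2(\log N)^2}\to\theta\in(0,\infty],\qquad\text{and put}\quad \sigma_N:=\frac{\sqrt{2T_N}}N.$$
Fix $\lambda\in[-1,1]\setminus\{0\}$ with $\lambda>-\sqrt\theta$. Write $\gamma:=|\lambda|$ and $\epsilon:=\sgn\lambda$. If $\gamma=1$, set $a_N:=\lambda m_N$ and $K_N:=1$. If $\gamma<1$, let $a_N$ be any sequence with $a_N/m_N\to\lambda$, and set
$$K_N:=\frac{N^2}{\sqrt{\log N}}\exp\Big\{-\frac{a_N^2}{2g\log N}\Big\}.$$
Measures on $\mathcal E:=\T\times(-\infty,\infty]$ carry the vague topology, and $\Rightarrow$ denotes convergence in law. The constant $C_\gamma\in(0,\infty)$ below is the one for the GFF in Theorem \ref{BL}. It does not depend on $\theta$.

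\begin{thm}\label{main}
Set $A_{\lambda,\theta}:=C_\gamma\,(1+\lambda/\sqrt\theta)^{-1/2}$. Then, on $\mathcal E$,
$$\frac1{K_N}\sum_{x\in\ZN}\delta_{\big(x/N,\ \epsilon(\sqrt{2L_{T_N}(x)}-\sigma_N-a_N)\big)}\ \Rightarrow\ \Pi_\gamma\big[A_{\lambda,\theta}Z_\gamma(\Phi)\big].$$
\end{thm}
Evaluating the measures on $\T\times(y,\infty]$ and $\T\times[0,\infty]$ gives the following.

\begin{cor}\label{cor1}
Let $Z_\gamma$ be the total mass of $Z_\gamma(\Phi)$, and let $y\in\R$.\\
(i) For $\theta\in(0,\infty]$,
$$P\Big(\max_x\sqrt{2L_{T_N}(x)}\le\sigma_N+m_N+y\Big)\to E\exp\{-\alpha^{-1}A_{1,\theta}Z_1e^{-\alpha y}\}.$$
(ii) For $\theta\in(1,\infty]$,
$$P\Big(\min_x\sqrt{2L_{T_N}(x)}\ge\sigma_N-m_N-y\Big)\to E\exp\{-\alpha^{-1}A_{-1,\theta}Z_1e^{-\alpha y}\}.$$
(iii) For $\gamma<1$,
$$K_N^{-1}\big|\{x:\epsilon(\sqrt{2L_{T_N}(x)}-\sigma_N-a_N)\ge0\}\big|\Rightarrow(\alpha\gamma)^{-1}A_{\lambda,\theta}Z_\gamma.$$
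\end{cor}
At the random time $\tau_{t_\theta}$, these fluctuations are dominated by those of the time itself. The next corollary identifies the error term in (\ref{abe}) and settles the borderline values of $\eta$.

\begin{cor}\label{cor2}
Let $0<\theta<\infty$, with $\theta>1$ for the minimum and the sign $-$. Then
$$\mathcal G_N:=\frac{\sqrt{2\tau_{t_\theta}}/N-\sqrt{2t_\theta}}{\sqrt{g\log N}}$$
converges in law to a standard Gaussian variable. Each of
$$\frac{\max_x\sqrt{2L_{\tau_{t_\theta}}(x)}-\sqrt{2t_\theta}-m_N}{\sqrt{g\log N}},\qquad
\frac{\min_x\sqrt{2L_{\tau_{t_\theta}}(x)}-\sqrt{2t_\theta}+m_N}{\sqrt{g\log N}},$$
$$\frac{\log|\mathcal L_N^\pm(\eta,\theta)|-(2-2\lambda^2)\log N}{2\lambda\sqrt{\log N}}\qquad\Big(0<\eta<1\pm\tfrac1{2\sqrt\theta},\ \lambda\text{ as in (\ref{abe})}\Big)$$
differs from $\mathcal G_N$ by a term tending to $0$ in probability. If $\eta=1\pm\frac1{2\sqrt\theta}$, then $P(\mathcal L_N^\pm(\eta,\theta)\ne\emptyset)\to\frac12$.
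\end{cor}

\begin{rem}
We do not treat times $o(N^2(\log N)^2)$, or the minimum at $\theta=1$. Theorem \ref{main} concerns one value of $\lambda$ at a time, and makes no claim about joint laws.
\end{rem}

Here is an informal explanation of the factor $(1+\lambda/\sqrt\theta)^{-1/2}$. Let $\phi,\tilde\phi$ be zero-average GFFs on $\ZN$. Near the level we study, the field $2L_{T_N}+\phi^2$ behaves like $(\tilde\phi+\sigma_N)^2$. Adding $\phi_x^2$ raises $\sqrt{2L_{T_N}(x)}$ by about $\phi_x^2/(2(\sigma_N+a_N))$. This is a $\chi^2$ variable of order one. It is nearly constant on a cluster and nearly independent between clusters. Such shifts keep the form of $\Pi_\gamma[Z]$ and multiply $Z$ by $(1+\lambda/\sqrt\theta)^{1/2}$. The proof justifies this picture and shows that the shifts can be undone.

\begin{rem}
The idea of solving an isomorphism identity for the unknown limit is taken from \cite{AB, CLS}; see also \cite{ABtree}. A factor analogous to ours appears on trees \cite{Atree}. Lemma \ref{iso} is a variant of the Dynkin and Eisenbaum isomorphisms, proved by integration by parts as in \cite{BHS}. For the cover time, Zhou \cite{Z} uses a related identity with a constraint on the total energy, in which the squared field at the root also shifts the time. He also transfers extremal results from the Dirichlet GFF to the torus.
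\end{rem}

Section \ref{prelim} contains the facts we need about the walk and the GFF. Theorem \ref{main} is proved in Section \ref{secmain}, and Corollary \ref{cor2} in Section \ref{seccor}.

Constants $c,C$ are positive, do not depend on $N$, and may change from line to line. We write $d$ for the Euclidean distance on $\ZN$ and $\overline f:=N^{-2}\sum_xf(x)$. A tight sequence is denoted by $O_P(1)$. For a field $Y$ on $\ZN$, we put
$$\mu[Y]:=K_N^{-1}\sum_x\delta_{(x/N,Y_x)}.$$

\section{Preliminary lemmas}\label{prelim}
Let $\Delta_N$ be the generator of $X$, let $G_q:=(q-\Delta_N)^{-1}$, and let
$$\Gamma_N(x):=\int_0^\infty(P(X_t=x)-N^{-2})dt,\qquad\Gamma:=\Gamma_N(0).$$
Let $\phi$ be the centered Gaussian field with covariance $\Gamma_N(x-x')$, independent of $X$. Then $\overline\phi=0$. The field $h:=\phi-\phi_0$ is the GFF pinned at $0$; its density on $\{h_0=0\}$ is proportional to $e^{\langle h,\Delta_Nh\rangle/2}$.

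\begin{lem}\label{green}
(i) We have $\Gamma=g\log N+O(1)$ and, for $x\neq0$,
$$|\Gamma_N(x)|\le C\Big(1+\log\frac N{d(0,x)}\Big),\qquad 0\le\Gamma-\Gamma_N(x)\le C\log(2+d(0,x)).$$
(ii) $G_q(x,x')=(qN^2)^{-1}+\Gamma_N(x-x')+O(qN^2)$.\\
(iii) $D:=\frac12(\overline{\phi^2}-\Gamma)$ has mean zero and bounded variance.
\end{lem}
{\it Proof.} Part (i) is standard; see, for example, \cite[Section 1.2]{Z}. The nonzero eigenvalues of $-\Delta_N$ satisfy $e_k\ge c|k|^2/N^2$, where $k\in[-N/2,N/2)^2\setminus\{0\}$. Hence $S:=N^{-4}\sum_ke_k^{-2}$ is bounded. By spectral expansion, the error in (ii) is at most $qN^2S$, and $\Var D=S/2$. $\Box$

\medskip
We call a tuple $(x_1,\dots,x_k)$ of $N$-dependent vertices {\it admissible} if $x_j/N\to u_j\in\T$ for all $j$, and $d(x_i,x_j)\le\log N$ for large $N$ whenever $u_i=u_j$. For $v\ge0$, let $\pi_v$ be the law with Laplace transform $b\mapsto e^{-vb/(1+b)}$. It is the law of a sum of Poisson$(v)$ many independent standard exponential variables.

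\begin{lem}\label{short}
(i) For $v>0$ and $0<b<1$, the expectation $E_z\exp\{bL_{vN^2\Gamma}(x)/\Gamma\}$ is bounded uniformly in $x,z$ and large $N$.\\
(ii) Let $(x_j)$ be admissible, let $z_N/N\to z\notin\{u_j\}$, and let $v_N\to v\ge0$. Under $P_{z_N}$,
$$\big(L_{v_NN^2\Gamma}(x_j)/\Gamma\big)_j\Rightarrow(S_{u_j})_j,$$
where the $S_u$ are independent with law $\pi_v$.
\end{lem}
{\it Proof.} Fix $R>0$, and let $\mathbf e$ be an independent exponential time of rate $q=R/(N^2\Gamma)$.

(i) The variable $L_{\mathbf e}(x)$ is dominated by an exponential variable of mean $G_q(x,x)=(1+1/R+o(1))\Gamma$. Choose $R$ with $b(1+1/R)<1$, and use $P(\mathbf e>vN^2\Gamma)=e^{-Rv}$.

(ii) Let $b_j\ge0$ and $f(x):=E_x\exp\{-\sum_jb_jL_{\mathbf e}(x_j)/\Gamma\}$. The resolvent identity gives
$$f(x)=1-\Gamma^{-1}\sum_jG_q(x,x_j)b_jf(x_j).$$
By Lemma \ref{green}, it follows that
$$f(z_N)=1-\frac1R\sum_jb_jf(x_j)+o(1),\qquad f(x_i)=f(z_N)-\sum_{j:u_j=u_i}b_jf(x_j)+o(1).$$
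Put $B_u:=\sum_{j:u_j=u}b_j$ and $B:=\sum_uB_u/(1+B_u)$. Solving these equations, we get $f(x_i)=f(z_N)/(1+B_{u_i})+o(1)$ and $f(z_N)\to R/(R+B)$.

As $R$ is arbitrary, the Laplace transform of the monotone function
$$v\mapsto E_{z_N}\exp\Big\{-\sum_jb_jL_{vN^2\Gamma}(x_j)/\Gamma\Big\}$$
converges to that of $e^{-vB}$. Both functions equal $1$ at $v=0$, and the second is continuous. So the functions themselves converge, locally uniformly on $[0,\infty)$. $\Box$

\medskip
Write $\ell_s:=L_{N^2s}$, so that $\overline{\ell_s}=s$. The next identity involves no stopping time and no condition on the endpoint of the walk.

\begin{lem}\label{iso}
For every bounded measurable $F$ on $[0,\infty)^{\ZN}$ with bounded support,
$$\int_0^\infty E\big[F(\ell_s+\tfrac12h^2)\big]ds=\int_0^\infty E\big[\sgn(\phi_0+\sqrt{2s})\,F\big(\tfrac12(\phi+\sqrt{2s})^2\big)\big]ds.$$
\end{lem}
{\it Proof.} By uniqueness of Laplace transforms, it suffices to consider $F(\ell)=e^{-\langle k,\ell\rangle}$ with $k\in(0,\infty)^{\ZN}$. Both sides then converge absolutely. Put $A:=\operatorname{diag}(k)-\Delta_N$ and $J:=Ee^{-\langle k,h^2\rangle/2}$. By the Feynman-Kac formula, the left side is $N^{-2}J\sum_aA^{-1}(0,a)$.

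Substituting $s=u^2/2$ and using the symmetry of $\phi$, the right side becomes
$$\frac12\int_\R u\,E\big[\sgn(\phi_0+u)F(\tfrac12(\phi+u)^2)\big]du.$$
Under $du\otimes P$, the field $\varphi:=\phi+u=h+(u+\phi_0)$ has density $c_Ne^{\langle\varphi,\Delta_N\varphi\rangle/2}$ on $\R^{\ZN}$, where $c_N$ is the normalizing constant of the density of $h$. Also $u=\overline\varphi$. Gaussian integration by parts, with $\sgn'=2\delta_0$, shows that the right side equals
$$\frac{c_N}{2N^2}\sum_a\int\varphi_a\sgn(\varphi_0)e^{-\langle\varphi,A\varphi\rangle/2}d\varphi=\frac{c_N}{N^2}\sum_aA^{-1}(a,0)\int_{\{\varphi_0=0\}}e^{-\langle\varphi,A\varphi\rangle/2}d\varphi.$$
The last integral is $J/c_N$, and $A$ is symmetric. $\Box$

\medskip
Let $Q:=(0,1)^2$ and $Q_N:=\{2,\dots,N-2\}^2$. Let $\psi$ be the GFF in $Q_N$ with zero boundary conditions, and let $\Psi$ be its continuum limit in $Q$. Define $Z_\gamma(\Psi)$ on $Q$ by (\ref{chaos}). We use the following known results.

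\begin{thm}\label{BL}
Let $\lambda=\gamma\in(0,1]$, with $a_N,K_N$ as above.\\
(i) There is $C_\gamma\in(0,\infty)$ such that $\mu[\psi-a_N]\Rightarrow\Pi_\gamma[C_\gamma Z_\gamma(\Psi)]$ vaguely on $Q\times\R$.\\
(ii) For every $\beta>\alpha$, the sum $\sum_xe^{\beta(\psi_x-m_N)}$ is tight.\\
(iii) For every $b$,
$$\lim_{r\to\infty}\limsup_{N\to\infty}P\big(\exists x,x':\ \psi_x,\psi_{x'}\ge m_N-b,\ r\le|x-x'|\le N/r\big)=0.$$
\end{thm}
For $\gamma<1$, part (i) is in \cite[Section 2]{BLint}. For $\gamma=1$, it is \cite[Corollary 2.2]{BLfull} together with \cite[Theorem 2.9]{BLconf}; see \cite{P} for the agreement of the different constructions of critical chaos. Part (ii) follows from \cite[Theorem 2.6]{BLfull}, and part (iii) from \cite[Theorem 1.1]{DZ}.

We now transfer this theorem to the torus. Put $\chi_x:=\epsilon(\phi_x-a_N)$ and $\alpha_N:=|a_N|/\Gamma$, so that $\alpha_N\to\alpha\gamma$. Let $\Lambda_N:=1$ if $\gamma<1$, and $\Lambda_N:=\log N$ if $\gamma=1$. The Gaussian density and Lemma \ref{green}(i) give
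\begin{equation}\label{density}
E\,\mu[\chi](\T\times dy)\le C\Lambda_N\,e^{-\alpha_Ny-y^2/(2\Gamma)}dy.
\end{equation}

\begin{lem}\label{torus}
On $\mathcal E$, we have $\mu[\chi]\Rightarrow\zeta:=\Pi_\gamma[C_\gamma Z_\gamma(\Phi)]$. Almost surely, $\zeta(\{0\}\times\R)=0$. Parts (ii) and (iii) of Theorem \ref{BL} hold for $\pm\phi$ on $\ZN$, with the distance $d$.
\end{lem}
{\it Proof.} By symmetry, assume $\lambda>0$. Apply the Markov property to $h$ and subtract the spatial average. This gives
$$\phi=\psi-\overline\psi+\Xi,$$
where $\psi$ is extended by zero, and $\Xi$ is independent of $\psi$ and harmonic in $Q_N$. For $x/N$ in a compact subset of $Q$, we have $\Var(\psi_x-\overline\psi)=g\log N+O(1)$, and hence $\Var\Xi_x=O(1)$. By the mean value and gradient estimates for discrete harmonic functions, the interpolated functions $\Xi(N\cdot)$ are tight for locally uniform convergence on $Q$.

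In particular, $|\phi-\psi|$ has a tight maximum on $[N/8,7N/8]^2$. Four translates of $[N/5,4N/5]^2$ cover the torus, and the law of $\phi$ is translation invariant. So (ii) and (iii) carry over to $\phi$. By (ii) if $\gamma=1$, and by (\ref{density}) if $\gamma<1$, the measures $\mu[\chi]$ are tight on $\mathcal E$, and their limit points have no mass at height $\infty$.

To identify the limit points, we first show that the convergence in Theorem \ref{BL}(i) holds jointly with the field. (For $\gamma=1$, compare \cite{BGL}.) For continuous $f$, we have $Z_\gamma(\Psi+f)=e^{\alpha\gamma f}Z_\gamma(\Psi)$. Moreover, adding $f(u)$ to the heights turns $\Pi_\gamma[Z]$ into $\Pi_\gamma[e^{\alpha\gamma f}Z]$ in law.

Let $f\in C_c^\infty(Q)+\R$, and write $\psi(f):=N^{-2}\sum_x\psi_xf(x/N)$. Let $G$ be the covariance operator of $\Psi$. Tilting by $e^{\psi(f)}$ adds to $\psi$ a deterministic function, which after rescaling converges locally uniformly to $Gf$. Let $F(\mu)=e^{-\langle\mu,k\rangle}$ with $0\le k\in C_c(Q\times\R)$. The Cameron-Martin formula, applied to $\psi$ and then to $\Psi$, gives
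\begin{align*}
E\big[e^{\psi(f)}F(\mu[\psi-a_N])\big]&\to e^{\langle f,Gf\rangle/2}E\big[F(\Pi_\gamma[C_\gamma Z_\gamma(\Psi+Gf)])\big]\\
&=E\big[e^{\langle\Psi,f\rangle}F(\Pi_\gamma[C_\gamma Z_\gamma(\Psi)])\big].
\end{align*}
By the continuity theorem for moment generating functions, $\mu[\psi-a_N]$ converges jointly with $\overline\psi$ and all $\psi(f)$. The limit is $\Pi_\gamma[C_\gamma Z_\gamma(\Psi)]$, coupled with $\overline\Psi:=\langle\Psi,1\rangle$ and $\langle\Psi,f\rangle$ through the same field $\Psi$.

Along a subsequence, $\Xi(N\cdot)$ converges to a continuous function $\Xi_\infty$, independent of these limits. Therefore, on $Q\times\R$,
$$\mu[\chi]\Rightarrow\Pi_\gamma\big[C_\gamma Z_\gamma(\Psi-\overline\Psi+\Xi_\infty)\big].$$
The field $\Psi-\overline\Psi+\Xi_\infty$ is the limit of $\phi$ against test functions on $Q$. So it has the law of $\Phi$ restricted to $Q$.

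It remains to consider $\T\setminus Q$. If $m$ is a finite random measure on $\T$ with translation invariant law, then $E[m(\cdot)/(1+m(\T))]$ is a multiple of Lebesgue measure. Hence $m$ almost surely does not charge a given null set. Apply this to $\zeta$ and to any limit point of $\mu[\chi]$, restricted to heights above $-b$. Neither charges $(\T\setminus Q)\times\R$, and the lemma follows. $\Box$

\section{Proof of Theorem \ref{main}}\label{secmain}
Set
$$M:=\sigma_N+a_N,\qquad\kappa:=\lim_{N\to\infty} M/\Gamma=\alpha(\sqrt\theta+\lambda)\in(0,\infty].$$
If $\epsilon=1$, then $\kappa>\alpha\gamma$. Fix $\beta>\alpha\gamma$, with $\beta<\kappa$ if $\epsilon=1$. Put $w(y):=1\wedge e^{\beta y}$.

We measure heights linearly in the local time, by
$$H(\ell):=\epsilon\,\frac{\ell-M^2/2}M.$$
If $y=\epsilon(\sqrt{2\ell}-M)$, then $H(\ell)=y+\epsilon y^2/(2M)$. On the range of possible $y$, this map is increasing, and it tends to the identity locally uniformly. So it suffices to prove the theorem for $\mu[H(L_{T_N})]$.

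Let $U$ be uniform on $[0,1]$ and independent of $X$ and $\phi$. Define
$$s_0:=T_N/N^2,\qquad s_+:=s_0+U-D,\qquad s_-:=s_+-\tfrac12\phi_0^2,$$
$$s_1:=\big(s_0-\tfrac12\phi_0^2-\sqrt{\log N}\big)\vee0.$$
Let $s_2$ be the point of $[s_1,s_1+2\sqrt{\log N}]$ closest to $s_-$. By Lemma \ref{green},
\begin{equation}\label{s2}
P(s_2=s_->0)\to1.
\end{equation}
We work with three fields:
\begin{align*}
Y&:=H(\ell_{s_1}),\\
Y'&:=H(\ell_{s_0})=Y+\epsilon V'/M,& V'&:=\ell_{s_0}-\ell_{s_1},\\
Y^*&:=H(\ell_{s_2}+\tfrac12h^2)=Y+\epsilon V^*/M,& V^*&:=\ell_{s_2}-\ell_{s_1}+\tfrac12h^2.
\end{align*}
The field $Y'$ is the one in the theorem, and $Y^*$ will be compared with the GFF. Both are perturbations of $Y$. Finally, set
$$\F:=\sigma(\phi_0,\ X_t:t\le N^2s_1),\qquad\xi_N:=\phi_0/\sqrt\Gamma,\qquad z_N:=X_{N^2s_1}.$$
The variables $Y,\xi_N,z_N$ are $\F$-measurable, and $\xi_N$ is standard Gaussian.

\begin{dfn}
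Let $W$ be a sequence of random fields on $\ZN$. Let $n_W(u,r,b)$ be the $\mu[W]$-mass of $\{u'\in\T:\operatorname{dist}(u,u')\le1/r\}\times[-b,\infty]$. We call $W$ regular if the following hold for all $b,\delta>0$.\\
(R1) $\langle\mu[W],w\rangle$ is tight.\\
(R2) $\lim_{r\to\infty}\limsup_NP(n_W(0,r,b)>\delta)=0$.\\
(R3) If $\gamma<1$, then $\lim_{r\to\infty}\limsup_NP(\sup_un_W(u,r,b)>\delta)=0$. If $\gamma=1$, then
$$\lim_{r\to\infty}\limsup_NP\big(\exists x,x':\ W_x,W_{x'}\ge-b,\ r\le d(x,x')\le N/r\big)=0.$$
\end{dfn}

For a probability measure $\rho$ on $\R$, we define a shift operation $\Theta_\rho$ on measures $\mu$ on $\mathcal E$. If $\gamma<1$, then $\Theta_\rho\mu$ is the convolution of $\mu$ with $\rho$ in the height variable. If $\gamma=1$, then $\mu$ is a point measure, and we add a $\rho$-distributed variable to the height of each point. Points with the same position $u\in\T$ receive the same variable, and different positions receive independent ones. In both cases, $\Theta_\rho\Theta_{\rho'}\mu$ has the law of $\Theta_{\rho*\rho'}\mu$.

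Let $\xi'$ be standard Gaussian. From now on, $\rho$ is the law of $\epsilon\xi'^2/(2\kappa)$. For $\xi\in\R$, let $\rho_\xi$ be the law of $\epsilon S/\kappa$, where $S$ has law $\pi_{\xi^2/2}$. Both laws are $\delta_0$ if $\kappa=\infty$. Since
$$Ee^{-b(\xi'-\xi)^2/2}=(1+b)^{-1/2}\exp\Big\{-\frac{\xi^2}2\cdot\frac b{1+b}\Big\},$$
we see that
\begin{equation}\label{noncentral}
\epsilon(\xi'-\xi)^2/(2\kappa)\ \text{ has law }\ \rho*\rho_\xi.
\end{equation}
Theorem \ref{main} is a consequence of three propositions.

\begin{prop}\label{p1}
We have $\mu[Y^*]\Rightarrow\zeta$. The sequences $Y^*$, $Y$ and $Y_{z_N+\,\cdot}$ are regular.
\end{prop}

\begin{prop}\label{p2}
Suppose that $(\xi_N,z_N/N,\mu[Y])\Rightarrow(\xi,z,\mu)$ along a subsequence. Along it,
$$\mu[Y']\Rightarrow\Theta_{\rho_\xi}\mu,\qquad\mu[Y^*]\Rightarrow\Theta_{\rho*\rho_\xi}\mu.$$
\end{prop}

\begin{prop}\label{p3}
Let $\mu_1,\mu_2$ be random measures on $\T\times\R$, which are point measures if $\gamma=1$. Suppose that $\langle\mu_i,w\rangle<\infty$ almost surely. If $\Theta_\rho\mu_1$ and $\Theta_\rho\mu_2$ have the same law, then so do $\mu_1$ and $\mu_2$.
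\end{prop}

\noindent{\it Proof of Theorem \ref{main} via Propositions \ref{p1}--\ref{p3}.}
By (R1), every subsequence has a further subsequence as in Proposition \ref{p2}. By Fatou's lemma, $\langle\mu,w\rangle$ and $\langle\zeta,w\rangle$ are almost surely finite. Let $\mu':=\Theta_{\rho_\xi}\mu$ be the corresponding limit of $\mu[Y']$. Then $\langle\mu',w\rangle<\infty$ almost surely, because $w(y+v)\le e^{\beta(v\vee0)}w(y)$ and $\int e^{\beta(v\vee0)}\rho_\xi(dv)<\infty$. By Propositions \ref{p1} and \ref{p2}, $\Theta_\rho\mu'$ has the law of $\zeta$. In particular, $\mu'$ has no mass at height $\infty$.

For non-atomic $Z$, the measure $\Theta_\rho\Pi_\gamma[Z]$ has the law of $\Pi_\gamma[IZ]$, where
$$I:=\int e^{\alpha\gamma v}\rho(dv)=(1-\alpha\lambda/\kappa)^{-1/2}=(1+\lambda/\sqrt\theta)^{1/2}.$$
For $\gamma=1$, this is the displacement theorem for Poisson processes. Hence $\mu'':=\Pi_\gamma[A_{\lambda,\theta}Z_\gamma(\Phi)]$ is also mapped by $\Theta_\rho$ to $\zeta$ in law. Moreover, $\mu''$ is in law a deterministic shift of $\zeta$, so $\langle\mu'',w\rangle<\infty$. By Proposition \ref{p3}, $\mu'$ has the law of $\mu''$. The subsequence was arbitrary, so the theorem follows. $\Box$

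\medskip
To prove the propositions, we need the conditional laws of $V'$ and $V^*$ given $\F$. They depend only on $(\xi_N,z_N)$.

\begin{lem}\label{incr}
(i) Let $A<\infty$ and $0<\beta'<\kappa$. For large $N$, on $\{|\xi_N|\le A\}$,
$$\max_xE[e^{\beta'V'_x/M}\mid\F]\le C,\qquad\max_xE[e^{\beta'V^*_x/M}\mid\F]\le C.$$
(ii) Fix values with $\xi_N\to\xi$ and $z_N/N\to z$. Let $(x_j)$ be admissible, with all $u_j\notin\{0,z\}$. Then the conditional law of $(\epsilon V'_{x_j}/M)_j$ converges to the law of $(S_{u_j})_j$, where the $S_u$ are independent with law $\rho_\xi$. The same holds for $V^*$, with $\rho*\rho_\xi$ in place of $\rho_\xi$.
\end{lem}
{\it Proof.} Given $\F$, the field $V'$ is the local time of a walk started at $z_N$ and run for time $N^2\Gamma(\xi_N^2/2+o(1))$. Since $M/\Gamma\to\kappa$, the claims for $V'$ follow from Lemma \ref{short}.

Next, we have
$$\tfrac12h^2\le V^*\le\tfrac12h^2+\big(\ell_{s_1+2\sqrt{\log N}}-\ell_{s_1}\big).$$
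The two terms on the right are independent given $\F$. The second is covered by Lemma \ref{short}(i), and by Lemma \ref{short}(ii) with $v=0$. Given $\F$, the field $h$ is Gaussian, with mean $-(1-\Gamma_N(x)/\Gamma)\phi_0$ and covariance $\Gamma_N(x-x')-\Gamma_N(x)\Gamma_N(x')/\Gamma$. So $h_x/\sqrt\Gamma$ has mean at most $2A$ in absolute value, and variance at most $1$. This proves (i). By Lemma \ref{green}(i), $(h_{x_j}/\sqrt\Gamma)_j$ converges in law to $(\xi'_{u_j}-\xi)_j$, with independent standard Gaussian $\xi'_u$. Now (\ref{noncentral}) proves (ii). $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{p1}.}
{\it Step 1: comparison with the GFF.} The spatial averages of the two fields in Lemma \ref{iso} are
$$s+\tfrac12\phi_0^2+D+\tfrac12\Gamma\qquad\text{and}\qquad s+D+\tfrac12\Gamma.$$
Take a bounded measurable $F$, and multiply it by the indicator that the spatial average of its argument lies in $[s_0+\Gamma/2,\,s_0+\Gamma/2+1]$. Lemma \ref{iso} then reads
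$$E\big[F(\ell_{s_-}+\tfrac12h^2);\,s_->0\big]=E\big[\sgn(\phi_0+\sqrt{2s_+})F\big(\tfrac12(\phi+\sqrt{2s_+})^2\big);\,s_+>0\big].$$
If $s_->0$, then $\sqrt{2s_+}>|\phi_0|$, and the sign is $+1$. By (\ref{s2}), the total variation distance between the laws of $\ell_{s_2}+\frac12h^2$ and $\frac12(\phi+\sqrt{2(s_+\vee0)})^2$ therefore tends to $0$.

We have $s_+-s_0=O_P(1)$, $\max|\phi|=O_P(\log N)$, and $\sigma_N=\sqrt{2s_0}\ge c\log N$. So replacing $\sqrt{2s_+}$ by $\sigma_N$ changes the last field by $O_P(1)$, uniformly in $x$. Consequently, $Y^*$ can be coupled with a copy of
$$\widehat Y:=H\big(\tfrac12(\phi+\sigma_N)^2\big)=\chi+\frac{\epsilon\chi^2}{2M}$$
so that $\max_x|Y^*_x-\widehat Y_x|\to0$ in probability. It is thus enough to prove the claims about $Y^*$ for $\widehat Y$.

{\it Step 2: the field $\widehat Y$.} At vertices with $\phi_x+\sigma_N\ge0$, the map $\chi_x\mapsto\widehat Y_x$ is increasing and tends to the identity locally uniformly. Consider a vertex with $\phi_x+\sigma_N<0$ and $\max(\chi_x,\widehat Y_x)\ge-b$. For large $N$, it satisfies $\phi_x\le-\max(\sigma_N,M)$. (If $\epsilon=1$, note that $\chi_x<-M$, so that $\widehat Y_x\ge-b$, which forces $|\phi_x+\sigma_N|\ge M-2b$.) We have $\liminf\max(\sigma_N,M)/m_N>\gamma$ and $K_N=N^{2-2\gamma^2+o(1)}$. Hence the expected number of such vertices is $o(K_N)$.

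Lemma \ref{torus} now gives $\mu[\widehat Y]\Rightarrow\zeta$, as well as (R2) and (R3). For (R3) with $\gamma<1$, we use that $Z_\gamma(\Phi)$ is non-atomic.

For (R1), the choice of $\beta$ gives $\epsilon\beta/M\le1/\Gamma$ for large $N$. Hence $w(\widehat Y_x)\le e^{\beta\chi_x+\chi_x^2/(2\Gamma)}$. By (\ref{density}), for all $b\ge0$,
$$E\Big[K_N^{-1}\sum_{x:\chi_x\le-b}w(\widehat Y_x)\Big]\le C\Lambda_Ne^{-(\beta-\alpha_N)b}.$$
If $\gamma<1$, take $b=0$. The other vertices contribute at most $\mu[\chi](\T\times[0,\infty])$, which is tight. If $\gamma=1$, take $b=\sqrt{\log N}$, so that the bound tends to $0$. The other vertices satisfy $w(\widehat Y_x)\le Ce^{\beta\chi_x}$, and $\sum_xe^{\beta\chi_x}$ is tight by Lemma \ref{torus}.

{\it Step 3: the field $Y$.} Fix $A$, and work on $\{|\xi_N|\le A\}$. By Lemma \ref{incr}(i), there is $b'$ such that $P(V^*_x>b'M\mid\F)\le\frac14$ for all $x$. Call $x$ good if $V^*_x\le b'M$. A good vertex satisfies $Y^*_x\ge Y_x-b'$ and $w(Y^*_x)\ge e^{-\beta b'}w(Y_x)$.

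Take any nonnegative $\F$-measurable weights on $\ZN$. By Markov's inequality, the good vertices carry at least half of the total weight with conditional probability at least $\frac12$. Using the weights $w(Y_x)$, we obtain
$$P\big(\langle\mu[Y],w\rangle>R,\ |\xi_N|\le A\big)\le2P\big(\langle\mu[Y^*],w\rangle>\tfrac12e^{-\beta b'}R\big).$$
Next, use as weights the indicator of the vertices counted in $n_Y(u,r,b)$, where $u$ is $\F$-measurable. This gives
$$P\big(n_Y(u,r,b)>\delta,\ |\xi_N|\le A\big)\le2P\big(n_{Y^*}(u,r,b+b')>\delta/2\big).$$
We take $u=0$ for (R2), and a maximizing $u$ for (R3) with $\gamma<1$. For (R3) with $\gamma=1$, choose an offending pair $\F$-measurably. Both of its vertices are good with conditional probability at least $\frac12$, and then the pair is offending for $Y^*$ at level $-b-b'$. Letting $A\to\infty$ last, we conclude that $Y$ is regular.

Finally, given $\phi_0$, the time $s_1$ is deterministic. The reversed path $(X_{N^2s_1-t}-z_N)_{t\le N^2s_1}$ is again a simple random walk from $0$. Its local time field is $\ell_{s_1}(z_N+\cdot)$. So $Y_{z_N+\,\cdot}$ has the law of $Y$. $\Box$

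\medskip
\noindent{\it Proof of Proposition \ref{p2}.}
We treat $Y^*$; the proof for $Y'$ is identical. If $\gamma=1$, define for $b\in\mathbb N$
$$d_{N,b}:=1\wedge\min\{d(x,x')/N:\ Y_x,Y_{x'}\ge-b,\ d(x,x')>\log N\}.$$
We may pass to a further subsequence and use Skorokhod's representation. Thus we assume that $\xi_N$, $z_N/N$, $\mu[Y]$, $\langle\mu[Y],w\rangle$ and all $d_{N,b}$ converge almost surely. By Proposition \ref{p1}, almost surely:
\begin{itemize}
\item $\langle\mu[Y],w\rangle$ is bounded, and $\langle\mu,w\rangle<\infty$;
\item $\mu$ does not charge $\{0,z\}\times(-\infty,\infty]$;
\item if $\gamma<1$, then $\mu(\cdot\times[-b,\infty])$ is non-atomic for each $b$;
\item if $\gamma=1$, then $\lim_Nd_{N,b}>0$ for each $b$.
\end{itemize}
Fix such a realization, and let $0\le f\in C_c(\mathcal E)$. It suffices to show that the conditional law of $\langle\mu[Y^*],f\rangle$ converges to the law of $\langle\Theta_{\rho*\rho_\xi}\mu,f\rangle$.

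We first remove the vertices with $Y_x<-b$. If $\epsilon=-1$, they contribute nothing for large $b$, because $Y^*\le Y$. If $\epsilon=1$, choose $\beta'\in(\beta,\kappa)$. Then $f(u,y)\le Ce^{\beta'y}$, and Lemma \ref{incr}(i) gives
$$E\Big[K_N^{-1}\sum_{x:Y_x<-b}f(x/N,Y^*_x)\,\Big|\,\F\Big]\le Ce^{-(\beta'-\beta)b}\langle\mu[Y],w\rangle.$$
This tends to $0$ as $b\to\infty$, uniformly in $N$. The same bound holds for the limit, since $\int e^{\beta'v}(\rho*\rho_\xi)(dv)<\infty$. So we may restrict $\mu[Y]$ and $\mu$ to $\T\times[-b,\infty]$, where $b$ is chosen with $\mu(\T\times\{-b\})=0$. The restrictions converge weakly.

Suppose $\gamma=1$. For large $N$, the number of remaining vertices is constant. We can label them $x_j$ so that the points $(x_j/N,Y_{x_j})$ converge to the points of the restricted $\mu$. Since $d_{N,\lceil b\rceil}$ stays away from $0$, the tuple $(x_j)$ is admissible. Its limiting positions avoid $0$ and $z$. Lemma \ref{incr}(ii) gives the claim.

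Suppose $\gamma<1$, and fix $\delta>0$. Consider vertices at distance at least $\delta N$ from $0$ and $z_N$. Lemma \ref{incr}(ii) holds along every admissible sequence, so by compactness it holds uniformly in the following sense. The conditional mean of $f(x/N,Y^*_x)$ is
$$\int f(x/N,Y_x+v)(\rho*\rho_\xi)(dv)+o(1),$$
and the conditional covariance of two such terms is $o(1)$ when $d(x,x')\ge\delta N$. The excluded vertices and pairs have asymptotically negligible mass as $\delta\downarrow0$, because the spatial marginal of the restricted $\mu$ is non-atomic. Thus the conditional mean of the restricted sum converges to the desired limit, and its conditional variance tends to $0$. $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{p3}.}
We may assume $\kappa<\infty$. Applying $\Theta_\rho$ once more, we see that $\Theta_{\rho*\rho}\mu_1$ and $\Theta_{\rho*\rho}\mu_2$ have the same law. The measure $\rho*\rho$ is the law of $\epsilon$ times an exponential variable of rate $\kappa$. For a function $f(p,y)$, put
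$$\mathcal Rf(p,y):=\int_0^\infty\kappa e^{-\kappa v}f(p,y+\epsilon v)dv.$$
Let $W(p,y)$ be measurable, of class $C^1$ in $y$, and zero for $|y|>b$. Suppose that $W$ and $\partial_yW$ are bounded. Integration by parts gives
\begin{equation}\label{invert}
W=\mathcal Rf_1,\qquad f_1:=W-\epsilon\kappa^{-1}\partial_yW.
\end{equation}
Let $f_0:=1_{\{|y|\le b+1\}}$. By the choice of $\beta$, we have $\mathcal Rf_0\le Cw$. Also $\mathcal Rf_0\ge c_0:=1-e^{-\kappa}$ on $\{|y|\le b\}$.

If $\gamma<1$, take $p=u\in\T$. Since $|f_1|\le Cf_0$, Fubini's theorem and (\ref{invert}) give $\langle\mu_i,W\rangle=\langle\Theta_{\rho*\rho}\mu_i,f_1\rangle$. The law of the right side does not depend on $i$, which proves the claim.

Now let $\gamma=1$. Each $\mu_i$ has finitely many points above any height. For each position $u$ that it charges, record the top height $y$ at $u$, and let $p$ consist of $u$ and the point measure of the gaps below $y$. This encodes $\mu_i$ as a point process $\{(p_j,y_j)\}_j$, on which $\Theta_{\rho*\rho}$ acts by independent shifts of the $y_j$. Write $E_i$ for the expectation under $\mu_i$. For measurable $0\le f\le1$, we get
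\begin{equation}\label{pgf}
E_1\prod_j\big(1-\mathcal Rf(p_j,y_j)\big)=E_2\prod_j\big(1-\mathcal Rf(p_j,y_j)\big).
\end{equation}
The function $f_1$ takes negative values, so we cannot insert it here directly. Assume $0\le W\le\frac12$, fix $0<\delta\le\frac12$, and define
$$F_i(t):=E_i\prod_j\big(1-\delta\mathcal Rf_0(p_j,y_j)-tW(p_j,y_j)\big),\qquad t\in\mathbb C.$$
Only finitely many factors depend on $t$. For $t\in[0,1]$, each of those lies in $[0,1-c_0\delta]$. So all factors have modulus at most $1$ when $t$ is within distance $c_0\delta$ of $[0,1]$. Hence $F_i$ is analytic in that region.

For small real $t$, we have $0\le\delta f_0+tf_1\le1$. Then (\ref{invert}) and (\ref{pgf}) give $F_1(t)=F_2(t)$. By analytic continuation, $F_1(1)=F_2(1)$. Since $\sum_j\mathcal Rf_0(p_j,y_j)\le C\langle\mu_i,w\rangle<\infty$, we may let $\delta\downarrow0$ and obtain
$$E_1\prod_j(1-W(p_j,y_j))=E_2\prod_j(1-W(p_j,y_j)).$$
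Take $W=1-e^{-tk}$, where $k\ge0$ has the regularity required of $W$ and $t>0$ is small. A Laplace transform is determined by its values on an interval, so $\sum_jk(p_j,y_j)$ has the same law for $i=1,2$. These sums determine the law of the point process. $\Box$

\section{Proof of Corollary \ref{cor2}}\label{seccor}
The second Ray-Knight theorem \cite{EKMRS} states that $L_{\tau_t}+\frac12h^2$ has the law of $\frac12(h+\sqrt{2t})^2$. Averaging over the torus, we find that
$$2\tau_{t_\theta}/N^2+\overline{h^2}\quad\text{has the law of}\quad(\sqrt{2t_\theta}-\phi_0)^2+\overline{\phi^2}.$$
The variables $\overline{h^2}$, $\overline{\phi^2}$ and $\phi_0^2$ have means $O(\log N)$. Subtract $2t_\theta$ from both sides and divide by $2\sqrt{2t_\theta}\sqrt{g\log N}$. This shows that $(\tau_{t_\theta}/N^2-t_\theta)/(\sqrt{2t_\theta}\sqrt{g\log N})$ is asymptotically standard Gaussian. Hence so is $\mathcal G_N$.

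Let $J_N(T)$ be any of the quantities compared with $\mathcal G_N$ in the corollary, with $L_{\tau_{t_\theta}}$ replaced by $L_T$. Then $J_N$ is nondecreasing in $T$. (For the thin points, note that $\lambda<0$.) For $v\in\R$, put
$$T_N(v):=\tfrac12N^2\big(\sqrt{2t_\theta}+v\sqrt{g\log N}\big)^2.$$
We claim that $J_N(T_N(v))\to v$ in probability. For the maximum and the minimum, this follows from Corollary \ref{cor1}(i) and (ii).

The set $\mathcal L_N^\pm(\eta,\theta)$ is defined by comparing $\sqrt{2L}$ with $\sqrt{2t_\theta}+2\sqrt g\lambda\log N$. At time $T_N(v)$, it is therefore the set in Corollary \ref{cor1}(iii) with $a_N=2\sqrt g\lambda\log N-v\sqrt{g\log N}$. For this choice,
$$\log K_N=(2-2\lambda^2)\log N+2\lambda v\sqrt{\log N}+O(\log\log N).$$
Since $0<Z_\gamma<\infty$ almost surely, the claim holds in this case too.

Now $\tau_{t_\theta}=T_N(\mathcal G_N)$, and $\mathcal G_N$ is tight. Apply the claim on a fine finite grid of values of $v$ and use monotonicity. This gives $J_N(\tau_{t_\theta})-\mathcal G_N\to0$ in probability.

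Finally, let $\eta=1\pm\frac1{2\sqrt\theta}$, so that $\lambda=\pm1$. Let $J_N$ be the normalized maximum for the sign $+$, and the normalized minimum for the sign $-$. The set $\mathcal L_N^\pm(\eta,\theta)$ is nonempty exactly when
$$\pm J_N(\tau_{t_\theta})\ge\frac{2\sqrt g\log N-m_N}{\sqrt{g\log N}}.$$
The right side tends to $0$, so the probability tends to $\frac12$. $\Box$

\end{document}
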